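\documentclass[10pt, a4paper, notitlepage]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[round]{natbib}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\given}{\,|\,}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Gaussian process methods for nonlinear inverse problems: coverage of credible bands and efficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the frequentist validity of credible sets derived from Gaussian process (GP) priors in mildly ill-posed, nonlinear inverse problems. We prove that if the prior is sufficiently smooth and the truth is somewhat smoother, then simultaneous credible bands for the unknown coefficient have at least their nominal coverage asymptotically. The same is true for credible balls in many other norms. The radius need not be inflated and the information equation need not be solvable. We also treat a prior on the scale of the GP. The results apply to Darcy's problem and to reversible diffusions in any dimension observed at low frequency. For the latter we obtain a Bernstein--von Mises theorem and efficient estimators as well.
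\end{abstract}

\section{Introduction}

GP priors are widely used to infer the coefficients of partial and stochastic differential equations. A main reason is that the posterior provides error bands along with an estimate, see for instance \cite{Stuart}. The standard test case is Darcy's problem. Here one observes noisy point values of the solution $u_\theta$ of
\begin{equation}\label{eq: darcy}
\nabla\cdot(e^{\theta}\nabla u)=g \ \text{ in } \OO, \qquad u=0 \ \text{ on } \partial\OO,
\end{equation}
and wants to recover the conductivity $e^\theta$. A second example is the recovery of $a$ and $b$ from observations $X_0,X_D,\dots,X_{nD}$ of a diffusion
\begin{equation}\label{eq: sde}
dX_t=b(X_t)\,dt+\sqrt{2a(X_t)}\,dB_t,
\end{equation}
with $D>0$ fixed. Contraction rates were obtained by \cite{GN} for the first problem, and by \cite{NS}, \cite{N24} and \cite{ABJN} for versions of the second. Such rates do not tell us whether a $95\%$ credible band contains the true coefficient. As far as we know this has remained open in both models.

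For linear problems the situation is well understood. Credible sets can have coverage zero \citep{Cox,Freedman}, but they are conservative if the prior undersmooths, see \cite{KVZ} and, for bands in regression, \cite{YBP}. For nonlinear problems the main tool has been the semiparametric Bernstein--von Mises (BvM) theorem \citep{N20,MNP}. It concerns smooth functionals or weak norms, and it requires solving an equation for the Fisher information operator. \cite{NP} showed that this is in general impossible in Darcy's problem, where the efficient information of smooth functionals can vanish. See also \cite{LCH}. For low frequency diffusions the LAN expansion is known in dimension one \citep{Wang}, but we are not aware of a BvM theorem in any dimension.

Several papers take other routes. Closest to ours is \cite{BPM}, who prove conservative coverage of credible intervals for a single linear functional, also in Darcy's problem, under a compatibility condition between prior and likelihood. \cite{SP} and \cite{Spok} obtain Gaussian approximations of posteriors and study elliptic credible sets, in the second paper for a relaxed model with an enlarged parameter. \cite{KSV} transfer coverage from a linear problem by placing the GP on a differential expression in the solution, instead of on the coefficient. \cite{GW} prove BvM theorems when the forward map is itself a nonlinear differential operator.

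Our first main result states that the ordinary credible band, computed from a scaled GP prior on the coefficient, has asymptotic coverage at least equal to its level. In fact this holds for credible balls for any smooth Banach space valued function of the parameter. We essentially assume only that the model is smooth and identifiable and that its linearisation is H\"older stable. For real functionals with a finite information bound the coverage is exact and the centre is efficient.

We arrive at this by developing an idea that \cite{WZ} used for continuously observed scalar diffusions, building on \cite{MVZ} and \cite{PSZ}. They write the random distance in the likelihood as an integral against local time. A single law of large numbers for the local time then replaces it by a Hilbert norm, for all parameters at once. After that the prior enters only through mass and complexity bounds, so that conjugacy plays no role. In our models the entire log-likelihood is an integral against an occupation measure. If one keeps track of the error in the law of large numbers, the same scheme gives the shape of the posterior and not just a rate. We show in this way that the posterior is close in total variation to that of a linear Gaussian model. Coverage then follows from a version of Anderson's inequality that tolerates a bias.

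Since conjugacy is not used in the approximation, it also applies to the prior on the scale proposed by \cite{WZ}. Our second main result gives coverage for this hierarchical procedure, after enlarging the radius by an arbitrarily small factor. We then verify our conditions for \eqref{eq: darcy} and for reversible diffusions with an unknown diffusion matrix and an unknown potential. For the diffusions we determine the information norm up to constants, which identifies the functionals with a finite information bound.

The results have limitations. The smoothness that we require of the prior is large, and we have not tried to minimise it. The truth is fixed and smoother than the prior, so we make no claim of adaptation or of minimax width. Severely ill-posed problems are not covered.

Section \ref{sec: model} introduces the setting and Section \ref{sec: main} contains the main results. The Gaussian approximation and some inequalities are derived in Section \ref{sec: aux}. Sections \ref{sec: proof1}--\ref{sec: proof4} give the proofs of the main results.

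\section{Model and prior}\label{sec: model}

Let $\TT^d$ be a flat torus and $\|h\|_t=\|(1-\Delta)^{t/2}h\|_{L^2(\TT^d)}$ for $t\in\RR$. Bounded domains are viewed as subsets of a large torus. We fix an infinite-dimensional linear space $\DD$ of smooth, possibly vector valued functions on $\TT^d$ and write $\Theta^t$ for its closure under $\|\cdot\|_t$. We shall use the interpolation inequalities for these norms, and the fact that for $t'<t$ the $j$th singular value of the embedding $\Theta^t\subset\Theta^{t'}$ is $O(j^{-(t-t')/d})$.

The parameter space is $\Theta^k$, for some $k>0$. We observe a stationary Markov chain $Z^n=(Z_0,\dots,Z_n)$ on a Polish space, with a transition density of the form
\[
p_\theta(z,z')=\exp\langle \xi(z,z'),F(\theta)\rangle_\HH .
\]
Here $\xi$ and $F$ take values in a separable Hilbert space $\HH$. Independent observations are a special case. The symbols $\PP$ and $\EE$ refer to the true parameter $\theta_0$, and $\mu_0$ is the true stationary density. We always write $h=\theta-\theta_0$ and $\xi_i=\xi(Z_{i-1},Z_i)$. The log-likelihood ratio given $Z_0$ is
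\begin{equation}\label{eq: occ}
\ell_n(h)=\Big\langle \sum_{i=1}^n\xi_i,\ F(\theta_0+h)-F(\theta_0)\Big\rangle_\HH .
\end{equation}
Typically $\HH$ is a Sobolev space, $F(\theta)=\log p_\theta$ and $\xi$ represents point evaluation. Then $\sum\xi_i$ is the occupation measure of the pairs $(Z_{i-1},Z_i)$.

With $\dot F$ the derivative of $F$ at $\theta_0$, the information norm is defined by $\|h\|_I^2=\EE\langle\xi_1,\dot Fh\rangle_\HH^2$. We fix numbers $\alpha$, $\kappa$ and $\tau$ such that
\begin{equation}\label{eq: par}
\kappa\ge0,\qquad 0<\tau\le 1/40,\qquad s:=\alpha-d\ge k+d/\tau,
\end{equation}
and make the following assumptions. Here and below $c,C>0$ are constants that do not depend on $n$ and may change from line to line.
\begin{enumerate}
\item[(A1)] The map $F:\Theta^k\to\HH$ is three times continuously differentiable, $\EE e^{\|\xi_1\|}<\infty$, and $p_{\theta_0}(z,z')\ge c\mu_0(z')$ for all $z,z'$.
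\item[(A2)] For $\theta\ne\theta_0$ we have $\PP(p_\theta(Z_0,Z_1)\ne p_{\theta_0}(Z_0,Z_1))>0$.
\item[(A3)] For $h\in\Theta^s$ we have $\|h\|_I\le C\|h\|_{-\kappa}$ and $\|h\|_k\le C\|h\|_I^{1-\tau}\|h\|_s^{\tau}$.
\end{enumerate}
If inverting the linearised problem costs a fixed number of derivatives, then the last inequality holds with $\tau$ of order $1/\alpha$. So \eqref{eq: par} amounts to taking $\alpha$ large.

Our priors have the form
\begin{equation}\label{eq: prior}
\theta\given\eta\ \sim\ \frac1{\sqrt\eta}\sum_{j=1}^\infty N_j\phi_j,
\end{equation}
with independent standard normal $N_j$ and an orthonormal basis $(\phi_j)$ of $\Theta^\alpha$. This is the GP with precision $\eta(1-\Delta)^\alpha$ and with the boundary conditions encoded in $\DD$. The series converges in $\Theta^s$ and its law $\Pi_\eta$ does not depend on the basis. We choose the basis that diagonalises $\|\cdot\|_I^2$. By (A3) and the min-max principle it can be ordered such that
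\begin{equation}\label{eq: sig}
0<\sigma_j:=\|\phi_j\|_I^2\le Cj^{-q},\qquad q=2(\alpha+\kappa)/d .
\end{equation}
We put
\[
\eta_n=n^{1/(1+q)}=n^{d/(2\alpha+2\kappa+d)},
\]
and note that $n/\eta_n=\eta_n^q$ and $\eta_n\le n^{\tau/2}$.

The hyperparameter $\eta$ will be either fixed or random. In both cases $\Pi$ denotes the prior, $\Pi(d\theta\given Z^n)\propto e^{\ell_n(h)}\Pi(d\theta)$ the posterior and $\bar\theta_n$ the posterior mean. They are well defined, because $\ell_n$ is continuous, $\EE e^{\ell_n(h)}=1$ and $\|\theta\|_k$ is integrable under our priors.

\section{Main results}\label{sec: main}

Let $\Psi$ be a measurable map from $\Theta^k$ to a separable Banach space. We assume that it is twice continuously differentiable near $\theta_0$ and that its derivative $\dot\Psi$ at $\theta_0$ is not zero. Fix $\gamma\in(0,1/2)$ and let $\hat r_n$ be the smallest number such that
\[
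\Pi\big(\theta:\|\Psi(\theta)-\Psi(\bar\theta_n)\|\le \hat r_n\given Z^n\big)\ge1-\gamma .
\]
The ball of radius $\hat r_n$ around $\Psi(\bar\theta_n)$ is the credible ball for $\Psi(\theta)$. If $k>d/2$ we can for instance take $\Psi(\theta)=\theta$ or $\Psi(\theta)=e^\theta$ with the supremum norm, which gives a simultaneous band. Balls in $L^2$ and pointwise intervals are other special cases. For real valued $\Psi$ the Cram\'er--Rao bound is
\[
v=\sup_{0\ne h\in\Theta^\alpha}\frac{(\dot\Psi h)^2}{\|h\|_I^2}=\sum_j\frac{(\dot\Psi\phi_j)^2}{\sigma_j}\in(0,\infty].
\]

\subsection{Fixed scale}

We first take $\eta=\eta_n$. This is the scaling commonly used to obtain contraction rates in nonlinear inverse problems, cf.\ \cite{GN}.

\begin{theorem}\label{thm: 1}
Assume \eqref{eq: par} and (A1)--(A3), and let $\theta_0\in\Theta^\beta$ for $\beta=\alpha+(1/2+\tau)d$. Let the prior be \eqref{eq: prior} with $\eta=\eta_n$.
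\begin{enumerate}
\item[(i)] We have $\hat r_n=O_P(n^{-1/2+\tau})$ and
\[
\liminf_{n\to\infty}\PP\big(\|\Psi(\theta_0)-\Psi(\bar\theta_n)\|\le\hat r_n\big)\ge1-\gamma .
\]
\item[(ii)] Suppose that $\Psi$ is real valued and $v<\infty$. Then the posterior law of $\sqrt n(\Psi(\theta)-\Psi(\bar\theta_n))$ converges weakly to $N(0,v)$, in probability. The estimator $\Psi(\bar\theta_n)$ is asymptotically linear in the efficient influence function, and $\sqrt n(\Psi(\bar\theta_n)-\Psi(\theta_0))$ converges in law to $N(0,v)$. In particular the probability in (i) tends to $1-\gamma$.
\end{enumerate}
\end{theorem}

Part (i) does not require a limit distribution, nor any compatibility between the norm of the ball, the prior and the information operator beyond (A3). The underlying mechanism is the one found by \cite{KVZ} in the linear case: the sampling covariance of the posterior mean is smaller than the posterior covariance. The additional smoothness of $\theta_0$ serves only to control the bias.

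\subsection{Prior on the scale}

Next we let the data choose the scale. We use the hyperprior
\begin{equation}\label{eq: hyper}
\frac1{\sqrt\eta}\sim\frac{E^{q/2}}{\sqrt n},
\end{equation}
where $E$ is standard exponential and independent of the $N_j$. For $d=1$ and $\kappa=0$ this is the Weibull prior of \cite{WZ}, whose baseline smoothness is $\alpha-1/2$ in our notation.

\begin{theorem}\label{thm: 2}
Let the model and $\theta_0$ be as in Theorem \ref{thm: 1}, with $\theta_0\ne0$, and let the prior be given by \eqref{eq: prior} and \eqref{eq: hyper}. Then $\hat r_n=O_P(n^{-1/2+\tau})$ and for every $A>1$,
\[
\liminf_{n\to\infty}\PP\big(\|\Psi(\theta_0)-\Psi(\bar\theta_n)\|\le A\hat r_n\big)\ge1-\gamma .
\]
Part (ii) of Theorem \ref{thm: 1} holds without change.
\end{theorem}

In the setting of \cite{WZ} this prior adapts to smoothness levels up to $\alpha$. Theorem \ref{thm: 2} concerns truths beyond that range. There the procedure keeps undersmoothing, and this is what makes its credible sets reliable.

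\subsection{Darcy's problem}

In the two applications $\alpha$ is an integer and
\begin{equation}\label{eq: choice}
k=2d+4,\qquad \alpha\ge 40(k+2)+d,\qquad \tau=\frac{k+2}{\alpha-d}.
\end{equation}
Then $k\le s/2$ and $d/\tau\le s/2$, so that \eqref{eq: par} holds.

Let $\OO\subset\RR^d$ be a smooth bounded domain, let $g$ be smooth and strictly positive on $\bar\OO$, and let $\DD=C_c^\infty(\OO)$. We observe independent pairs $Z_i=(X_i,Y_i)$. The point $X_i$ is uniform on $\OO$ and, given $X_i$, the response $Y_i$ is $N(u_\theta(X_i),1)$, where $u_\theta$ solves \eqref{eq: darcy}.

\begin{theorem}\label{thm: 3}
Under \eqref{eq: choice}, conditions (A1)--(A3) hold in Darcy's problem for every $\theta_0\in\Theta^\alpha$ and $\kappa\in[0,1]$. Hence, if $\theta_0\in\Theta^\beta$, Theorems \ref{thm: 1} and \ref{thm: 2} apply to the credible bands for $\theta$ and for $e^\theta$.
\end{theorem}

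So the obstruction found by \cite{NP} does not invalidate Bayesian uncertainty quantification, even simultaneously over the domain.

\subsection{Diffusions observed at low frequency}

Let the state space $\OO$ be either $\TT^d$ or a smooth, bounded, connected domain with reflecting boundary. The parameter is $\theta=(S,V)$, with $S$ a field of symmetric matrices and $V$ a real function. We put $a=\exp S$ and consider the generator
\[
L_\theta u=e^{-V}\nabla\cdot(e^Va\nabla u).
\]
This is the general reversible case of \eqref{eq: sde}. The drift is $b=\dv a+a\nabla V$ and the invariant density is $\mu_\theta\propto e^V$. We observe $Z_i=X_{iD}$.

For $\DD$ we take any infinite-dimensional linear space of smooth pairs $(S,V)$ which in the periodic case satisfy $\int V=0$, and in the reflected case are supported in a fixed compact set $\OO_0\subset\OO$. Scalar $S$ and $V=0$ give the model of \cite{N24}, up to the link function. The choice $S=0$ gives a gradient drift with known diffusion matrix. A dot denotes the derivative at $\theta_0$ in the direction $h=(\dot S,\dot V)$.

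\begin{theorem}\label{thm: 4}
Assume \eqref{eq: choice} and let $D>0$ and $\theta_0\in\Theta^\alpha$. Then for $h\in\Theta^k$,
\begin{equation}\label{eq: equiv}
c\|h\|_*\le\|h\|_I\le C\|h\|_*,\qquad \|h\|_*:=\|\dot a\|_{-2}+\|\dv\dot a\|_{-2}+\|\dot V\|_0 .
\end{equation}
Conditions (A1)--(A3) hold with $\kappa=0$, and also with $\kappa=1$ if $V=0$ throughout $\DD$. Hence, if $\theta_0\in\Theta^\beta$, Theorems \ref{thm: 1} and \ref{thm: 2} apply to the credible band for $(a,b)$.
\end{theorem}

By \eqref{eq: equiv} we have $v<\infty$ if and only if $\dot\Psi$ is bounded for $\|\cdot\|_*$. The BvM theorem in part (ii) therefore covers, provided $\dot\Psi\neq0$, the stationary means $\int w\mu_\theta$ with $w\in L^2$ and the averages $\int wa_{ij}$ and $\int wb_i$ with $w\in H^2$.

\section{Auxiliary results}\label{sec: aux}

In this section we assume \eqref{eq: par}, (A1)--(A3) and $\theta_0\in\Theta^\alpha$.

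\subsection{The occupation measure and the likelihood}

By (A1) the true transition kernel is $c\mu_0+(1-c)Q$, for a Markov kernel $Q$ that preserves $\mu_0$. Correlations and total variation distances to equilibrium therefore decay geometrically. Summing variances over an orthonormal basis of $\HH$ gives the law of large numbers
\begin{equation}\label{eq: lln}
\EE\|\mathbb G_n\|_\HH^2\le C,\qquad \mathbb G_n=\frac1{\sqrt n}\sum_{i=1}^n(\xi_i-\EE\xi_i).
\end{equation}
With $K(h)=-\EE\ell_1(h)$, formula \eqref{eq: occ} becomes
\begin{equation}\label{eq: split}
\ell_n(h)=\sqrt n\,\langle\mathbb G_n,F(\theta_0+h)-F(\theta_0)\rangle_\HH-nK(h).
\end{equation}

The exponential moment in (A1) allows us to differentiate $\int p_\theta(z,z')\,dz'=1$ twice under the integral at $\theta_0$. The first derivative shows that the scores $\zeta_i(h)=\langle\xi_i,\dot Fh\rangle_\HH$ are martingale differences. The second shows that the Hessian of $K$ at $0$ is $\|\cdot\|_I^2$. Hence, as $\|h\|_k\to0$,
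\begin{equation}\label{eq: kl}
K(h)=\tfrac12\|h\|_I^2+O(\|h\|_k^3).
\end{equation}
We write $\Delta_n=n^{-1/2}\sum_{i\le n}\zeta_i$, so that $\Delta_n(h)=\langle\mathbb G_n,\dot Fh\rangle_\HH$, and we identify $\Theta^k$ with its dual.

Let $J=\lceil n^\tau\rceil$. The singular value decomposition of $\Theta^s\subset\Theta^k$ provides an orthogonal projection $\pi$ in $\Theta^k$ of rank $J$ such that
\begin{equation}\label{eq: proj}
\|h-\pi h\|_k\le CJ^{-(s-k)/d}\|h\|_s\le Cn^{-1}\|h\|_s .
\end{equation}

\begin{lemma}\label{lem: coupling}
For every $n$ one can construct, jointly with $Z^n$, a centred Gaussian element $W$ of the dual of $\Theta^k$ with $\EE W(h)^2=\|h\|_I^2$ such that, simultaneously for all $h\in\Theta^s$,
\[
|\Delta_n(h)-W(h)|\le O_P(1)\big(n^{-1/8+\tau}\|h\|_k+n^{-1}\|h\|_s\big).
\]
\end{lemma}

\begin{proof}
We use Yurinskii's coupling \citep[Chapter 10, Theorem 10]{Pollard}. It states that for independent centred vectors $Y_i$ in $\RR^J$ and $\delta>0$, there is a centred Gaussian vector $Y$ with the covariance of $\sum Y_i$ such that
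\[
\PP\Big(\Big|\sum Y_i-Y\Big|>3\delta\Big)\le C_0\chi\Big(1+\frac{|\log\chi|}J\Big),\qquad \chi=\frac J{\delta^{3}}\sum\EE|Y_i|^3,
\]
where $C_0$ is universal.

Split $\{1,\dots,n\}$ into blocks of length $\lfloor n^{1/4}\rfloor$, separated by gaps of length $\lceil\log^2n\rceil$. There are $O(n^{3/4}\log^2n)$ indices outside complete blocks. By orthogonality they contribute $O_P(n^{-1/8}\log n)$ to $\pi\Delta_n$. Let $Y_i$ be the contribution of the $i$th block. The joint law of the $Y_i$ is within total variation distance $n(1-c)^{\log^2n}$ of the product of its marginals, so we may couple them to independent copies. Burkholder's inequality in Hilbert space gives $\EE|Y_i|^3\le Cn^{-9/8}$, whence $\sum\EE|Y_i|^3\le Cn^{-3/8}$. For $\delta=n^{-1/8+\tau}$ we get $\chi\le Cn^{-2\tau}$.

The resulting vector $Y$ has the covariance of $\pi\zeta_1$, up to a scalar factor $1+O(n^{-1/4}\log^2n)$ that we remove by rescaling. Since $\EE\|\zeta_1\|^2<\infty$, there is a Gaussian law on $\Theta^k$ with the covariance of $\zeta_1$. We draw $W$ from this law conditionally on $\pi W=Y$. Then $\|\pi(\Delta_n-W)\|=O_P(n^{-1/8+\tau})$, while $\|\Delta_n\|$ and $\|W\|$ are $O_P(1)$. Now write $h=\pi h+(h-\pi h)$ and apply \eqref{eq: proj}.
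\end{proof}

The log-likelihood ratio of the linearised Gaussian model is
\[
\tilde\ell_n(h)=\sqrt n\,W(h)-\tfrac n2\|h\|_I^2 .
\]
It also satisfies $\EE e^{\tilde\ell_n(h)}=1$. For $R>0$ we define
\[
\eps_n=n^{-1/2+\tau},\qquad B_n=\{h:\|h\|_s\le R,\ \|h\|_k\le\eps_n\}.
\]

\begin{lemma}\label{lem: lik}
Let $R>0$ be fixed.
\begin{enumerate}
\item[(i)] We have $\sup_{B_n}|\ell_n-\tilde\ell_n|=O_P(n^{-1/8+2\tau})$.
\item[(ii)] With probability tending to one, both $\ell_n$ and $\tilde\ell_n$ are at most $-n^\tau$ on $\{h:\|h\|_s\le R\}\setminus B_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). By \eqref{eq: lln}--\eqref{eq: kl} and Taylor's formula for $F$ we have, uniformly on $B_n$,
\[
\ell_n(h)=\sqrt n\Delta_n(h)-\tfrac n2\|h\|_I^2+O_P(\sqrt n\eps_n^2+n\eps_n^3).
\]
The remainder is $O_P(n^{-1/2+3\tau})$. By Lemma \ref{lem: coupling}, replacing $\Delta_n$ by $W$ costs $O_P(n^{-1/8+2\tau})$.

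(ii). The ball $\{\|h\|_s\le R\}$ is convex and compact in $\Theta^k$. On it $F(\theta_0+\cdot)$ is Lipschitz, and (A3) gives $\|h\|_I^2\ge c\|h\|_k^{2/(1-\tau)}$. As $2/(1-\tau)<3$, it follows from \eqref{eq: kl} that $K(h)\ge c\|h\|_k^{2/(1-\tau)}$ for $h$ in the ball with $\|h\|_k$ small. By (A2) and Jensen's inequality the continuous function $K$ is positive away from $0$. By compactness the bound thus extends to the whole ball, with a smaller $c$. So on the ball both log-likelihoods are at most
\[
\sqrt n\|h\|_k\Big(O_P(1)-c\sqrt n\|h\|_k^{(1+\tau)/(1-\tau)}\Big).
\]
For $\|h\|_k>\eps_n$ the first factor exceeds $n^\tau$ and the subtracted term exceeds $cn^{\tau^2/(1-\tau)}$, which tends to infinity.
\end{proof}

\subsection{General approximation result}

Let $\tilde\Pi(d\theta)\propto e^{\tilde\ell_n(h)}\Pi(d\theta)$ be the posterior in the linearised model. Put
\[
\nu_j=n\sigma_j,\qquad z_j=W(\phi_j)/\sqrt{\sigma_j},\qquad \vartheta_j=\langle\theta_0,\phi_j\rangle_\alpha .
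\]
The $z_j$ are independent standard normal variables. Under $\Pi_\eta$ the coordinates $h_j$ of $h$ are independent $N(-\vartheta_j,1/\eta)$, and $\tilde\ell_n(h)=\sum(\sqrt{\nu_j}z_jh_j-\nu_jh_j^2/2)$. Completing squares we find that
\begin{equation}\label{eq: marg}
2\log\int e^{\tilde\ell_n}\,d\Pi_\eta=-\eta\|\theta_0\|_\alpha^2-\sum_j\log\Big(1+\frac{\nu_j}\eta\Big)+\sum_j\frac{(\sqrt{\nu_j}z_j-\eta\vartheta_j)^2}{\nu_j+\eta}.
\end{equation}
Moreover, under $\tilde\Pi$ and given $\eta$, the element $h$ is distributed as $m_\eta+G_\eta$, where
\begin{equation}\label{eq: post}
m_\eta=\sum_j\frac{\sqrt{\nu_j}z_j-\eta\vartheta_j}{\nu_j+\eta}\phi_j,\qquad G_\eta=\sum_j\frac{N_j}{\sqrt{\nu_j+\eta}}\phi_j .
\end{equation}
By \eqref{eq: sig} and comparison with an integral,
\begin{equation}\label{eq: dim}
\sum_j\frac{\nu_j}{\nu_j+\eta}\le\sum_j\log\Big(1+\frac{\nu_j}\eta\Big)\le C\Big(\frac n\eta\Big)^{1/q}.
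\end{equation}
We denote the mean of $h$ under $\tilde\Pi$ by $\tilde h_n$.

\begin{theorem}\label{thm: general}
Consider the prior \eqref{eq: prior}, with $\eta=\eta_n$ or with $\eta$ as in \eqref{eq: hyper}. Then
\[
\|\Pi(\cdot\given Z^n)-\tilde\Pi\|_{TV}=O_P(n^{-1/8+2\tau}),\qquad \|\bar\theta_n-\theta_0-\tilde h_n\|_k=O_P(n^{-5/8+3\tau}).
\]
If $R$ is large enough then, with probability tending to one, the integral of $1+\|h\|_k$ over $B_n^c$ is at most $4e^{-\eta_n}$ under both posteriors.
\end{theorem}

\begin{proof}
We start with the prior mass. Both priors give mass at least $e^{-\eta_n}$ to $\{\eta_n\le\eta\le2\eta_n\}$ for large $n$, since under \eqref{eq: hyper} this is the event $\{2^{-1/q}\eta_n\le E\le\eta_n\}$. By \eqref{eq: marg} and \eqref{eq: dim} there is therefore a constant $C_1$ such that
\begin{equation}\label{eq: pm}
\int e^{\tilde\ell_n}\,d\Pi\ge e^{-C_1\eta_n}.
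\end{equation}

Next we bound the remaining mass. By Fernique's theorem and by \eqref{eq: hyper},
\begin{equation}\label{eq: rm}
\Pi_\eta(\|\theta\|_s>x)\le2e^{-c\eta x^2},\qquad \Pi(\eta<e^{-M}\eta_n)\le\exp(-e^{M/q}\eta_n)
\end{equation}
for all $x,M>0$. Choosing first $M$ and then $R$ large, we get $\Pi(\|h\|_s>R)\le e^{-2(C_1+2)\eta_n}$ for large $n$. The prior second moment of $\|h\|_k$ is bounded in $n$. So if $l$ is either $\ell_n$ or $\tilde\ell_n$, then by Fubini and Cauchy--Schwarz,
\[
\EE\int_{\|h\|_s>R}(1+\|h\|_k)e^{l}\,d\Pi\le Ce^{-(C_1+2)\eta_n}.
\]
We combine this with Markov's inequality, Lemma \ref{lem: lik}(ii) and $\eta_n\le n^{\tau/2}$. It follows that with probability tending to one,
\begin{equation}\label{eq: out}
\int_{B_n^c}(1+\|h\|_k)e^{l}\,d\Pi\le e^{-(C_1+1)\eta_n}.
\end{equation}

Now \eqref{eq: pm} and \eqref{eq: out} give $\int_{B_n}e^{\tilde\ell_n}d\Pi\ge e^{-C_1\eta_n}/2$, and then Lemma \ref{lem: lik}(i) gives $\int_{B_n}e^{\ell_n}d\Pi\ge e^{-C_1\eta_n}/4$, both with probability tending to one. This proves the last assertion. It remains to compare the two posteriors conditioned on $B_n$. By Lemma \ref{lem: lik}(i) the ratio of their densities is uniformly $1+O_P(n^{-1/8+2\tau})$. Since $\|h\|_k\le\eps_n$ on $B_n$, the other two assertions follow.
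\end{proof}

\subsection{Gaussian probabilities of balls}

Anderson's theorem states that if $G$ is a centred Gaussian element and $\mathcal C$ is closed, convex and symmetric, then for every $x$ the even function $t\mapsto\PP(G+tx\in\mathcal C)$ is nonincreasing in $|t|$ \citep{Anderson}. We need a consequence that allows a shift. It is expressed in terms of the reproducing kernel Hilbert space (RKHS), for which we refer to \cite{VZ}.

\begin{lemma}\label{lem: anderson}
Let $G_1$ and $G_2$ be independent centred Gaussian elements of a separable Hilbert space. Suppose that $x$ has norm at most $\delta$ in the RKHS of $G_1+G_2$. Then for every closed, convex, symmetric set $\mathcal C$,
\[
\PP(G_1+x\in\mathcal C)\ge\PP(G_1+G_2\in\mathcal C)-2\delta .
\]
\end{lemma}

\begin{proof}
We can write $x=x_1+x_2$, where $x_i$ has norm $\delta_i\le\delta$ in the RKHS of $G_i$. Put $f(t)=\PP(G_1+tx_2\in\mathcal C)$. The total variation distance between the laws of $G_1+x_1$ and $G_1$ is at most $\delta_1$, so the left-hand side is at least $f(1)-\delta$. If $x_2=0$ we conclude by Anderson's theorem. Otherwise $G_2$ is distributed as $Nx_2/\delta_2+G_3$, with $N$ standard normal and $G_3$ an independent centred Gaussian element. Two applications of Anderson's theorem give
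\[
\PP(G_1+G_2\in\mathcal C)\le\EE f(N/\delta_2)\le f(1)+\PP(|N|<\delta_2)\le f(1)+\delta .\qedhere
\]
\end{proof}

From here on we use the seminorm $|h|=\|\dot\Psi h\|$. It is continuous on $\Theta^k$ and not identically zero. Let $H_\eta(x)=\PP(|G_\eta|\le x)$, and let $\delta_\eta$ be the norm of the bias $\EE m_\eta$ in the RKHS of $G_\eta$. Both also depend on $n$.

\begin{lemma}\label{lem: bias}
For all $x$ we have $\PP(|m_\eta|\le x)\ge H_\eta(x)-2\delta_\eta$. If $\theta_0\in\Theta^\beta$, then $\delta_\eta\to0$ uniformly in $\eta\le e^M\eta_n$, for every fixed $M$.
\end{lemma}

\begin{proof}
The coordinates of $m_\eta$ are independent, with variances $\nu_j/(\nu_j+\eta)^2\le1/(\nu_j+\eta)$. The first claim thus follows from Lemma \ref{lem: anderson} with $G_1=m_\eta-\EE m_\eta$. For the second, note that
\[
\delta_\eta=\Big(\sum_j\frac{\eta^2\vartheta_j^2}{\nu_j+\eta}\Big)^{1/2}
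=\sup\big\{\eta\langle\theta_0,h\rangle_\alpha:\ h\in\Theta^\alpha,\ n\|h\|_I^2+\eta\|h\|_\alpha^2\le1\big\}.
\]
Let $t=\beta-\alpha$ and $\rho=(1-\tau)t/\alpha$. Interpolation and (A3) give
\[
\langle\theta_0,h\rangle_\alpha\le\|\theta_0\|_\beta\|h\|_{\alpha-t}\le C\|h\|_0^{t/\alpha}\|h\|_\alpha^{1-t/\alpha}\le C\|h\|_I^{\rho}\|h\|_\alpha^{1-\rho}.
\]
Hence $\delta_\eta^2\le C\eta(\eta/n)^\rho\le C\eta_n^{1-q\rho}$. This tends to zero, because $q\rho\ge(1-\tau)(1+2\tau)>1$.
\end{proof}

To dispense with inflation we must know that $|G_\eta|$ does not concentrate on intervals as short as our approximation errors. Put $\omega_n=n^{-1/2-3\tau/2}$.

\begin{lemma}\label{lem: anti}
Suppose that $\eta/\eta_n$ is bounded away from $0$ and $\infty$. Then $H_\eta(x)\le C\sqrt n\,x$ for $x\ge0$, and
\[
\sup_{x\in\RR}\big(H_\eta(x+\omega_n)-H_\eta(x)\big)\to0 .
\]
\end{lemma}

\begin{proof}
By Hahn--Banach there is a linear functional $\psi\ne0$ dominated by $|\cdot|$. The $\phi_j$ span a dense subspace of $\Theta^k$, so $\psi(\phi_j)\ne0$ for some $j$. The normal variable $\psi(G_\eta)$ then has variance at least $\psi(\phi_j)^2/(n\sigma_j+\eta)\ge c/n$. This proves the first claim.

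Fix $\epsilon>0$. For $x\le\epsilon/\sqrt n$ the increment is at most $C\epsilon+o(1)$ by the first claim, so let $x>\epsilon/\sqrt n$. By \eqref{eq: proj} we have $|G_\eta-\pi G_\eta|=O_P(1/n)=o_P(\omega_n)$. The vector $\pi G_\eta$ is supported on a subspace of dimension at most $J$, on which its density decreases along rays. A change of variables therefore gives $\PP(|\pi G_\eta|\le ty)\le t^J\PP(|\pi G_\eta|\le y)$ for $t\ge1$. Uniformly in $x>\epsilon/\sqrt n$ we obtain
\begin{align*}
H_\eta(x+\omega_n)&\le\PP(|\pi G_\eta|\le x+2\omega_n)+o(1)\\
&\le\Big(\frac{x+2\omega_n}{x-\omega_n}\Big)^J\PP(|\pi G_\eta|\le x-\omega_n)+o(1).
\end{align*}
The factor in front tends to one since $J\omega_n\sqrt n\to0$, and the last probability is at most $H_\eta(x)+o(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm: 1}}\label{sec: proof1}

\subsection{Reduction to the linear model}\label{sec: red}

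This step is valid for both priors. Theorem \ref{thm: general} shows that the posterior concentrates on $B_n$ and that $\|\bar\theta_n-\theta_0\|_k=O_P(\eps_n)$. Hence $\hat r_n=O_P(\eps_n)$. Because $\tau<1/36$, both $\eps_n^2$ and $n^{-5/8+3\tau}$ are $o(\omega_n)$. By Taylor's formula and Theorem \ref{thm: general} we thus have, with probability tending to one,
\begin{equation}\label{eq: lin}
\sup_{h\in B_n}\big\|\Psi(\theta_0+h)-\Psi(\bar\theta_n)-\dot\Psi(h-\tilde h_n)\big\|\le\omega_n .
\end{equation}
Taking $h=0$ we see that on this event
\begin{equation}\label{eq: err}
\|\Psi(\theta_0)-\Psi(\bar\theta_n)\|\le|\tilde h_n|+\omega_n .
\end{equation}
The definition of $\hat r_n$, the bound \eqref{eq: lin} and the total variation approximation give
\begin{equation}\label{eq: rad}
\tilde\Pi\big(|h-\tilde h_n|\le\hat r_n+\omega_n\big)\ge1-\gamma-o_P(1).
\end{equation}

\subsection{Coverage}

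Now let $\eta=\eta_n$. Then $\tilde h_n=m_\eta$ and the left-hand side of \eqref{eq: rad} is $H_\eta(\hat r_n+\omega_n)$. Fix $0<\epsilon<1/2-\gamma$ and let $x_n$ be the smallest number with $H_\eta(x_n)\ge1-\gamma-\epsilon$. It is deterministic. By Lemma \ref{lem: anti},
\[
H_\eta(x_n+2\omega_n)\le H_\eta(x_n-\omega_n)+o(1)\le1-\gamma-\epsilon+o(1).
\]
Comparing with \eqref{eq: rad} we find that $\hat r_n\ge x_n+\omega_n$ with probability tending to one. By \eqref{eq: err} and Lemma \ref{lem: bias}, the coverage probability is then at least
\[
\PP(|m_\eta|\le x_n)-o(1)\ge1-\gamma-\epsilon-o(1).
\]
Since $\epsilon$ is arbitrary, this proves (i).

\subsection{Efficiency}\label{sec: eff}

Write $\psi_j=\dot\Psi\phi_j$. The variable $\sqrt n\,\dot\Psi G_\eta$ is centred normal with variance $\sum\psi_j^2/(\sigma_j+\eta/n)$. This variance is at most $v$ and tends to $v$. Together with \eqref{eq: lin} and Theorem \ref{thm: general} this gives the convergence of the posterior.

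By Cauchy--Schwarz the mean of $\sqrt n\,\dot\Psi m_\eta$ is at most $\sqrt v\,\delta_\eta$ in absolute value. Hence, by Lemma \ref{lem: bias} and dominated convergence,
\[
\sqrt n\,\dot\Psi m_\eta=\sum_j\frac{\psi_jW(\phi_j)}{\sigma_j+\eta/n}+o(1)=\sum_j\frac{\psi_j}{\sigma_j}W(\phi_j)+o_P(1).
\]
The last sum is $N(0,v)$. By \eqref{eq: lin} with $h=0$, the left-hand side equals $\sqrt n(\Psi(\bar\theta_n)-\Psi(\theta_0))+o_P(1)$. It follows in particular that the coverage tends to $1-\gamma$.

Finally, we may replace $W$ by $\Delta_n$ in the last sum. For finitely many terms this is Lemma \ref{lem: coupling}. The tails are uniformly small in $L^2$, because the $\Delta_n(\phi_j)$ are also uncorrelated with variances $\sigma_j$. So $\Psi(\bar\theta_n)$ has influence function $\sum_j\psi_j\zeta_1(\phi_j)/\sigma_j$. This lies in the closed span of the scores and has covariance $\dot\Psi h$ with $\zeta_1(h)$, so it is the efficient influence function.

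\section{Proof of Theorem \ref{thm: 2}}\label{sec: proof2}

We view $\tilde\Pi$ as a joint law of $(\eta,h)$ and put $t=\log(\eta/\eta_n)$. We show that $t$ concentrates near a deterministic point, and then compare with a fixed scale.

\subsection{Concentration of the scale}

By \eqref{eq: pm} and Markov's inequality, a deterministic set of prior mass at most $e^{-(C_1+2)\eta_n}$ has $\tilde\Pi$-mass $o_P(e^{-\eta_n})$. By \eqref{eq: rm} this applies to $\{t<-M\}$ if $M$ is large. It also applies to $\{t>M,\ h\in B_n\}$, on which $\|\theta\|_s>\|\theta_0\|_k/2>0$ for large $n$. With Theorem \ref{thm: general} we get $\tilde\Pi(|t|>M)=O_P(e^{-\eta_n})$.

The prior density of $t$ is $q^{-1}\eta_ne^{-t/q}\exp(-\eta_ne^{-t/q})$. Put $w_j(t)=\nu_j/(\nu_j+\eta)$ and
\[
U_n(t)=\eta_ne^{-t/q}+\tfrac12\eta_ne^t\|\theta_0\|_\alpha^2+\tfrac12\sum_j\Big(\log\Big(1+\frac{\nu_j}\eta\Big)-w_j(t)\Big).
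\]
By \eqref{eq: marg} and Cauchy--Schwarz, the $\tilde\Pi$-density of $t$ on $[-M,M]$ is proportional to $\exp(-U_n+R_n)$, where
\[
|R_n(t)|\le C\log n+\Big|\sum_j(z_j^2-1)w_j(t)\Big|+\delta_\eta\Big(\sum_jz_j^2w_j(t)\Big)^{1/2}+\delta_\eta^2 .
\]
We have $w_j'=-w_j(1-w_j)$, and $\sum w_j\le C\eta_n$ on $[-M,M]$ by \eqref{eq: dim}. The first sum and its derivative in $t$ thus have variance $O(\eta_n)$. The second sum is largest at $t=-M$, where it is $O_P(\eta_n)$. It follows that $\sup_{|t|\le M}|R_n(t)|=O_P(\sqrt{\eta_n})$.

The $j$th summand in $U_n$ has derivative $-w_j^2$, which is increasing. Hence $|U_n'|\le C\eta_n$ and $U_n''\ge c\eta_n$ on $[-M,M]$. If $t_n$ minimises $U_n$ over this interval, then
\[
c\eta_n(t-t_n)^2\le U_n(t)-U_n(t_n)\le C\eta_n|t-t_n|,\qquad |t|\le M.
\]
For the interval $I_n=\{t:|t-t_n|\le\eta_n^{-1/8}\}$ we conclude that
\begin{equation}\label{eq: conc}
\tilde\Pi(t\notin I_n)\le C\eta_n\exp\big(-c\eta_n^{3/4}+O_P(\eta_n^{1/2})\big)+O_P(e^{-\eta_n})=o_P(1/n).
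\end{equation}

\subsection{Comparison with a fixed scale}

Let $\eta_*=\eta_ne^{t_n}$ and $e_n=\EE|G_{\eta_*}|$. Lemma \ref{lem: anti} gives $e_n\ge c/\sqrt n$, so that $\omega_n=o(e_n)$. By Anderson's theorem, a centred Gaussian element whose covariance is at most $y^2$ times that of $G_{\eta_*}$ has expected seminorm at most $ye_n$. In particular, the unit ball of the RKHS of $G_{\eta_*}$ is bounded in seminorm by $Ce_n$. From \eqref{eq: post} we compute
\[
\frac{\partial m_\eta}{\partial t}=-\sum_j\frac{\eta(\sqrt{\nu_j}z_j+\nu_j\vartheta_j)}{(\nu_j+\eta)^2}\phi_j .
\]
For $t\in I_n$ the coordinates have variances at most $C/(\nu_j+\eta_*)$, and the mean has RKHS norm at most $C\delta_\eta$. Integrating over $I_n$, and using the same $N_j$ in all $G_\eta$, we obtain
\[
\EE\sup_{t\in I_n}|m_\eta-m_{\eta_*}|=o(e_n),\qquad \sup_{t\in I_n}\EE|G_\eta-G_{\eta_*}|=o(e_n).
\]
By \eqref{eq: conc} and the last assertion of Theorem \ref{thm: general}, the event $\{t\notin I_n\}$ contributes $o_P(1/n)$ to $\tilde h_n$. Since also $|m_{\eta_*}|=O_P(e_n)$, it follows that
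\begin{equation}\label{eq: mean}
|\tilde h_n-m_{\eta_*}|=o_P(e_n).
\end{equation}
Consequently, under $\tilde\Pi$ we can represent $h-\tilde h_n$ as $G_{\eta_*}$ plus a term with seminorm $o_P(e_n)$.

Fix $0<\epsilon<1/2-\gamma$ and let $x_n$ be the $(1-\gamma-\epsilon)$-quantile of $|G_{\eta_*}|$. The representation and \eqref{eq: rad} give $\hat r_n\ge x_n-o_P(e_n)$. By \eqref{eq: err}, \eqref{eq: mean} and Lemma \ref{lem: bias}, we have $\|\Psi(\theta_0)-\Psi(\bar\theta_n)\|\le x_n+o_P(e_n)$ with probability at least $1-\gamma-\epsilon-o(1)$. The mean of a seminorm of a centred Gaussian element is at most a universal multiple of its median \citep[Section 3.1]{LT}, so $e_n\le Cx_n$. This proves the coverage statement for every $A>1$. The bound for $\hat r_n$ was obtained in Section \ref{sec: red}.

If $\Psi$ is real valued and $v<\infty$, then $e_n\le\sqrt{v/n}$. All remainders above are then $o_P(n^{-1/2})$, and Section \ref{sec: eff} applies with $\eta=\eta_*$.

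\section{Proof of Theorem \ref{thm: 3}}\label{sec: proof3}

In this section and the next, $r$ is the even number in $\{d+1,d+2\}$. By Sobolev embedding $\Theta^k\subset C^{r+1}$ and $\theta_0\in C^s$.

The operator $\mathcal L_\theta=\nabla\cdot(e^\theta\nabla)$ is an isomorphism from $H^r(\OO)\cap H_0^1(\OO)$ onto $H^{r-2}(\OO)$ that depends smoothly on $\theta\in\Theta^k$. So $\theta\mapsto u_\theta$ is smooth with values in the algebra $H^r(\OO)$. Relative to the product of the uniform and the standard normal law, the log-density of an observation is $yu_\theta(x)-u_\theta(x)^2/2$. We take $\HH=H^r(\OO)\times H^r(\OO)$, $F(\theta)=(u_\theta,-u_\theta^2/2)$ and $\xi=(y\delta_x,\delta_x)$, where $\delta_x$ represents evaluation at $x$. Then (A1) holds. Moreover $\|h\|_I$ is a constant multiple of $\|\dot u\|_{L^2}$, where
\begin{equation}\label{eq: udot}
\mathcal L_{\theta_0}\dot u=-\nabla\cdot(e^{\theta_0}h\nabla u_0),\qquad \dot u|_{\partial\OO}=0,\qquad u_0=u_{\theta_0}.
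\end{equation}

We recall a known stability estimate, cf.\ \cite{NGW}. If $w\in C^1(\bar\OO)$ vanishes on $\partial\OO$, then integration by parts gives
\[
\int\nabla\cdot(w\nabla u_0)\,we^{-Mu_0}=\frac12\int w^2e^{-Mu_0}\big(\Delta u_0+M|\nabla u_0|^2\big).
\]
Since $\Delta u_0+\nabla\theta_0\cdot\nabla u_0=ge^{-\theta_0}\ge c$, the last bracket is bounded below by a positive constant for large $M$. Hence
\begin{equation}\label{eq: transport}
\|w\|_{L^2}\le C\|\nabla\cdot(w\nabla u_0)\|_{L^2}.
\end{equation}
If $u_\theta=u_0$, then the right-hand side vanishes for $w=e^\theta-e^{\theta_0}$. This proves (A2).

Elliptic regularity in \eqref{eq: udot} gives $\|\dot u\|_{H^s}\le C\|h\|_s$. So by \eqref{eq: transport} with $w=e^{\theta_0}h$ and interpolation,
\[
\|h\|_0\le C\|\dot u\|_{H^2}\le C\|h\|_I^{1-2/s}\|h\|_s^{2/s}.
\]
We insert this into $\|h\|_k\le\|h\|_0^{1-k/s}\|h\|_s^{k/s}$. As $(1-2/s)(1-k/s)\ge1-\tau$ and $\|h\|_I\le C\|h\|_s$, the second inequality in (A3) follows. For the first, let $f\in L^2(\OO)$ and observe that
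\[
\int\dot uf=\int h\,e^{\theta_0}\nabla u_0\cdot\nabla\mathcal L_{\theta_0}^{-1}f .
\]
The function multiplying $h$ extends to $\TT^d$ with $H^1$-norm at most $C\|f\|_{L^2}$. Thus $\|h\|_I\le C\|h\|_{-1}$.

\section{Proof of Theorem \ref{thm: 4}}\label{sec: proof4}

We write $H_N^j$ for the functions in $H^j(\OO)$ with vanishing normal derivative. In the periodic case this condition is void and $\OO_0=\TT^d$. Since $a=I$ near the boundary, $L_\theta$ has domain $H_N^2$ for every $\theta$. It is self-adjoint and nonpositive in $L^2(\mu_\theta)$. Let $P_{\theta,t}=e^{tL_\theta}$.

\subsection{Smoothness and identifiability}

For $0\le j\le r-2$ the operator $1-L_\theta:H_N^{j+2}\to H^j(\OO)$ is an isomorphism, by elliptic regularity, and it depends smoothly on $\theta\in\Theta^k$. Let $\Gamma=\{1+ye^{\pm3\pi i/4}:y\ge0\}$, oriented upwards. Then
\begin{equation}\label{eq: contour}
P_{\theta,t}=(1-L_\theta)^{-r/2}\frac1{2\pi i}\int_\Gamma(1-z)^{r/2}e^{tz}(z-L_\theta)^{-1}\,dz .
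\end{equation}
By the spectral theorem the resolvents are bounded from $L^2$ to $H_N^2$, uniformly on $\Gamma$ and locally uniformly in $\theta$. The same is then true of their derivatives in $\theta$, which are sums of products of resolvents and derivatives of $L_\theta$. Hence for $t>0$ the map $\theta\mapsto P_{\theta,t}$ is smooth with values in the bounded operators from $L^2$ to $H^r$.

The embedding $H^r\subset L^2$ is Hilbert--Schmidt. So the kernel $p_{\theta,t}$ depends smoothly on $\theta$ as an element of $L^2(\OO\times\OO)$. The symmetric kernel $k_t(x,y)=p_{\theta,t}(x,y)e^{-V(y)}$ satisfies
\[
k_{3t}=(P_{\theta,t}\otimes P_{\theta,t})k_t .
\]
Taking $t=D/3$, we see that $\theta\mapsto p_\theta=p_{\theta,D}$ is smooth with values in $\HH=H^r(\OO\times\OO)$. As $r>d$, this space is an algebra of continuous functions. By the parabolic maximum principle $p_\theta$ is strictly positive on $\bar\OO\times\bar\OO$, so $F(\theta)=\log p_\theta$ is smooth as well. Thus (A1) holds, with $\xi$ representing point evaluation.

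If $p_\theta=p_{\theta_0}$, then the invariant densities agree, and the normalisation of $V$ gives $V=V_0$. The two generators are then self-adjoint in the same space and have the same exponential. Hence they are equal and $a=a_0$. This proves (A2).

\subsection{The information norm}

Let $L=L_{\theta_0}$ and let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\mu_0)$. Let $(e_j)_{j\ge0}$ be an orthonormal basis with $Le_j=-\lambda_je_j$ and $0=\lambda_0<\lambda_1\le\cdots$. Elliptic regularity and Sobolev embedding give
\begin{equation}\label{eq: c4}
\|u\|_{C^4}\le C\|(1-L)^{d+2}u\|_{L^2}
\end{equation}
on the domain of $L^{d+2}$, which contains $C_c^\infty(\OO)$ and all $e_j$. The derivative of the generator is
\begin{equation}\label{eq: ldot}
\dot Lu=\dot a:\nabla^2u+\dot b\cdot\nabla u,\qquad \dot b=\dv\dot a+\dot a\nabla V_0+a_0\nabla\dot V .
\end{equation}

Let $\dot P$ be the derivative of $P_{\theta,D}$ and put $M_{jl}=\langle\dot Le_j,e_l\rangle$. By Duhamel's formula,
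\[
\langle\dot Pe_j,e_l\rangle=c_{jl}M_{jl},\qquad c_{jl}=\int_0^De^{-t\lambda_j-(D-t)\lambda_l}\,dt,
\]
cf.\ \cite{N24}. Since $p_{\theta_0}$ and $\mu_0$ are bounded away from $0$ and $\infty$, $\|h\|_I^2$ is equivalent to the squared Hilbert--Schmidt norm $\sum_{j,l}c_{jl}^2M_{jl}^2$ of $\dot P$. The weights are symmetric and satisfy
\begin{equation}\label{eq: cjl}
\frac{ce^{-D\lambda_j}}{1+\lambda_l}\le c_{jl}\quad\text{for all }j,l,\qquad c_{jl}\le\frac{C(1+\lambda_j)e^{-D\lambda_j}}{1+\lambda_l}\quad\text{for }j\le l .
\end{equation}

\subsubsection{Upper bound}

For $u,w\in H_N^2$, integration by parts gives
\[
\langle\dot Lu,w\rangle=-\int\mu_0\,\dot a\nabla u\cdot\nabla w-\int\dot V\,\nabla\cdot(\mu_0wa_0\nabla u).
\]
The first term is symmetric in $u$ and $w$. It equals $\int w\nabla\cdot(\mu_0\dot a\nabla u)$, and is hence bounded by $C\|h\|_*\|u\|_{C^4}\|w\|_{H^2}$. The second term is bounded by $C\|\dot V\|_0$ times the smaller of $\|u\|_{C^2}\|w\|_{H^1}$ and $\|u\|_{H^2}\|w\|_{C^1}$. The $H^2$-norm is equivalent to $\|(1-L)\cdot\|_{L^2}$ on $H_N^2$, so by duality
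\[
\sum_l\frac{M_{jl}^2+M_{lj}^2}{(1+\lambda_l)^2}\le C\|h\|_*^2\|e_j\|_{C^4}^2 .
\]
With \eqref{eq: c4} and \eqref{eq: cjl} this yields
\[
\|h\|_I^2\le C\|h\|_*^2\sum_j(1+\lambda_j)^{2d+6}e^{-2D\lambda_j}.
\]
The sum is finite by Weyl's law.

\subsubsection{Lower bound}

By \eqref{eq: cjl}, for every $j$ there is a constant $C_j$ such that $|\langle\dot Le_j,w\rangle|\le C_j\|h\|_I\|w\|_{H^2}$ for all $w\in H_N^2$. The function $\dot Le_j$ is supported in $\OO_0$. We take $w=\chi f/\mu_0$, with $f\in H^2(\TT^d)$ and a cutoff $\chi\in C_c^\infty(\OO)$ equal to one on $\OO_0$. After enlarging $C_j$ this gives
\begin{equation}\label{eq: one}
\|\dot Le_j\|_{-2}\le C_j\|h\|_I .
\end{equation}

We now combine finitely many of these inequalities. \cite{ABJN} use that the gradients of finitely many eigenfunctions have no common zero. We need the corresponding fact for the vectors $y_j(x)=(\nabla^2e_j(x),\nabla e_j(x))$, consisting of a symmetric matrix and an element of $\RR^d$. By \eqref{eq: c4}, the eigenfunction expansion of any $u\in C_c^\infty(\OO)$ converges in $C^4$. The Hessian and gradient of such a $u$ at a given point are arbitrary. So for every $x\in\OO$ the $y_j(x)$ span the whole space. By compactness there is a $j_0$ such that $Y=\sum_{j\le j_0}y_jy_j^\top$ is invertible on a neighbourhood of $\OO_0$. According to \eqref{eq: ldot}, $\dot Le_j$ is the inner product of $y_j$ and $(\dot a,\dot b)$. Therefore
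\[
(\dot a,\dot b)=\sum_{j\le j_0}(Y^{-1}y_j)\,\dot Le_j .
\]
After a cutoff the coefficients $Y^{-1}y_j$ are $C^2$ functions on $\TT^d$, and hence multipliers of $H^{-2}$. By \eqref{eq: one} we conclude that
\begin{equation}\label{eq: ab}
\|\dot a\|_{-2}+\|\dot b\|_{-2}\le C\|h\|_I .
\end{equation}

It remains to treat $\dot V$. The derivative of $\mu_\theta$ is $w\mu_0$, with $w=\dot V-\langle\dot V,1\rangle$. We differentiate the identity $\int(P_{\theta,D}f)\mu_\theta=\int f\mu_\theta$ and then take $f=w$. This gives
\[
(1-e^{-D\lambda_1})\langle w,w\rangle\le\langle w-P_{\theta_0,D}w,w\rangle=\langle\dot Pw,1\rangle\le C\|h\|_I\|w\|_{L^2}.
\]
Either $\int\dot V=0$ or $\dot V$ vanishes on $\OO\setminus\OO_0$. In both cases $\|\dot V\|_0\le C\|w\|_{L^2}\le C\|h\|_I$. Together with \eqref{eq: ab} and the formula for $\dot b$ in \eqref{eq: ldot}, this also bounds $\|\dv\dot a\|_{-2}$. The proof of \eqref{eq: equiv} is complete.

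\subsection{Condition (A3)}

The derivative of the matrix exponential at a symmetric matrix is invertible. So $\dot S\mapsto\dot a$ is a pointwise linear map which, together with its inverse, has $C^2$ coefficients. Hence \eqref{eq: equiv} implies that
\[
c\|h\|_{-2}\le\|h\|_I\le C\|h\|_0,
\]
and that $\|h\|_I\le C\|h\|_{-1}$ if $\dot V=0$. Since $(k+2)/(s+2)\le\tau$, interpolation gives $\|h\|_k\le\|h\|_{-2}^{1-\tau}\|h\|_s^\tau$, and (A3) follows. Finally, $\theta\mapsto(a,b)$ is a smooth map from $\Theta^k$ to the continuous functions. Its derivative is injective by \eqref{eq: ldot} and the normalisation of $V$, so it is an admissible choice of $\Psi$.

\begin{thebibliography}{99}\small

\bibitem[Alberti et~al.(2024)]{ABJN} Alberti, G.S., Barnes, D., Jambhale, A. and Nickl, R. (2024). On low frequency inference for diffusions without the hot spots conjecture. arXiv:2410.19393.

\bibitem[Anderson(1955)]{Anderson} Anderson, T.W. (1955). The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. \emph{Proc. Amer. Math. Soc.} \textbf{6}.

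\bibitem[Baek et~al.(2024)]{BPM} Baek, Y., Papagiannouli, K. and Mukherjee, S. (2024). On the frequentist coverage of Bayes posteriors in nonlinear inverse problems. Preprint.

\bibitem[Cox(1993)]{Cox} Cox, D.D. (1993). An analysis of Bayesian inference for nonparametric regression. \emph{Ann. Statist.} \textbf{21}.

\bibitem[Freedman(1999)]{Freedman} Freedman, D. (1999). On the Bernstein--von Mises theorem with infinite-dimensional parameters. \emph{Ann. Statist.} \textbf{27}.

\bibitem[Gaudlitz and Wang(2026)]{GW} Gaudlitz, S. and Wang, S. (2026). Bernstein--von Mises theorems for Bayesian probabilistic numerics. arXiv:2609.04124.

\bibitem[Giordano and Nickl(2020)]{GN} Giordano, M. and Nickl, R. (2020). Consistency of Bayesian inference with Gaussian process priors in an elliptic inverse problem. \emph{Inverse Problems} \textbf{36}.

\bibitem[Knapik et~al.(2011)]{KVZ} Knapik, B.T., van der Vaart, A.W. and van Zanten, J.H. (2011). Bayesian inverse problems with Gaussian priors. \emph{Ann. Statist.} \textbf{39}.

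\bibitem[Koers et~al.(2024)]{KSV} Koers, G., Szab\'o, B. and van der Vaart, A.W. (2024). Linear methods for non-linear inverse problems. Preprint.

\bibitem[Ledoux and Talagrand(1991)]{LT} Ledoux, M. and Talagrand, M. (1991). \emph{Probability in Banach Spaces}. Springer.

\bibitem[Liu et~al.(2026)]{LCH} Liu, Y., Chang, X. and Hu, Q. (2026). Minimax estimation of linear functionals in the Darcy inverse problem. arXiv:2611.01290.

\bibitem[van der Meulen et~al.(2006)]{MVZ} van der Meulen, F.H., van der Vaart, A.W. and van Zanten, J.H. (2006). Convergence rates of posterior distributions for Brownian semimartingale models. \emph{Bernoulli} \textbf{12}.

\bibitem[Monard et~al.(2021)]{MNP} Monard, F., Nickl, R. and Paternain, G.P. (2021). Statistical guarantees for Bayesian uncertainty quantification in nonlinear inverse problems with Gaussian process priors. \emph{Ann. Statist.} \textbf{49}.

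\bibitem[Nickl(2020)]{N20} Nickl, R. (2020). Bernstein--von Mises theorems for statistical inverse problems I: Schr\"odinger equation. \emph{J. Eur. Math. Soc.} \textbf{22}.

\bibitem[Nickl(2024)]{N24} Nickl, R. (2024). Consistent inference for diffusions from low frequency measurements. \emph{Ann. Statist.} \textbf{52}.

\bibitem[Nickl et~al.(2020)]{NGW} Nickl, R., van de Geer, S. and Wang, S. (2020). Convergence rates for penalized least squares estimators in PDE constrained regression problems. \emph{SIAM/ASA J. Uncertain. Quantif.} \textbf{8}.

\bibitem[Nickl and Paternain(2022)]{NP} Nickl, R. and Paternain, G.P. (2022). On some information-theoretic aspects of non-linear statistical inverse problems. \emph{Proc. Int. Cong. Math. 2022}.

\bibitem[Nickl and S\"ohl(2017)]{NS} Nickl, R. and S\"ohl, J. (2017). Nonparametric Bayesian posterior contraction rates for discretely observed scalar diffusions. \emph{Ann. Statist.} \textbf{45}.

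\bibitem[Pokern et~al.(2013)]{PSZ} Pokern, Y., Stuart, A.M. and van Zanten, J.H. (2013). Posterior consistency via precision operators for Bayesian nonparametric drift estimation in SDEs. \emph{Stochastic Process. Appl.} \textbf{123}.

\bibitem[Pollard(2002)]{Pollard} Pollard, D. (2002). \emph{A User's Guide to Measure Theoretic Probability}. Cambridge University Press.

\bibitem[Spokoiny(2019)]{Spok} Spokoiny, V. (2019). Bayesian inference for nonlinear inverse problems. Preprint.

\bibitem[Spokoiny and Panov(2019)]{SP} Spokoiny, V. and Panov, M. (2019). Accuracy of Gaussian approximation in nonparametric Bernstein--von Mises theorem. Preprint.

\bibitem[Stuart(2010)]{Stuart} Stuart, A.M. (2010). Inverse problems: a Bayesian perspective. \emph{Acta Numer.} \textbf{19}.

\bibitem[van der Vaart and van Zanten(2008)]{VZ} van der Vaart, A.W. and van Zanten, J.H. (2008). Reproducing kernel Hilbert spaces of Gaussian priors. \emph{IMS Collections} \textbf{3}.

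\bibitem[van Waaij and van Zanten(2016)]{WZ} van Waaij, J. and van Zanten, J.H. (2016). Gaussian process methods for one-dimensional diffusions: optimal rates and adaptation. \emph{Electron. J. Stat.} \textbf{10}.

\bibitem[Wang(2018)]{Wang} Wang, S. (2018). The nonparametric LAN expansion for discretely observed diffusions. arXiv:1802.02009.

\bibitem[Yang et~al.(2017)]{YBP} Yang, Y., Bhattacharya, A. and Pati, D. (2017). Frequentist coverage and sup-norm convergence rate in Gaussian process regression. Preprint.

\end{thebibliography}

\end{document}
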